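# The cutoff profile of the stochastic Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the total-variation limit profile of the heat-bath dynamics for the Ising model on $(\mathbb Z/n\mathbb Z)^d$, in every dimension, whenever $\beta<\beta_c$ or $h\ne0$. The profile is an explicit Gaussian error function around time $\frac d{2\lambda}\log n$, where $\lambda$ is the infinite-volume spectral gap. In the same regime the coupling time has Gumbel fluctuations, as conjectured by Collevecchio, Elçi, Garoni and Weigel. We also prove cutoff with a Gaussian profile for all translation-invariant finite-range spin systems with soft constraints and strong spatial mixing, including the planar Potts model at every $\beta<\beta_c$.

## 1. Introduction

Let $S$ be a finite set with $|S|\ge 2$, and let $\Phi:S^{\mathbb Z^d}\to\mathbb R$ depend on a set of sites of diameter at most $r$, where $r\ge1$. Distances are in $\ell^\infty$, and $\theta_x$ denotes translation. On $\mathbb T_n=(\mathbb Z/n\mathbb Z)^d$ let $\pi_n\propto\exp(-\sum_x\theta_x\Phi)$.

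Let $\Pi_\Lambda$ be the kernel that resamples the spins in $\Lambda$ from their conditional law. The heat-bath dynamics has generator $\mathcal L=\sum_x(\Pi_x-I)$, semigroup $P_t$, and Dirichlet form
$$\mathcal E=\sum_x\mathcal E_x,\qquad \mathcal E_x(g)=\|g-\Pi_xg\|_2^2.$$
Write $\mu^\sigma_{n,t}$ for its law at time $t$ started from $\sigma$, and $\|\cdot\|$ for total variation. Set $d_n(t)=\max_\sigma\|\mu_{n,t}^\sigma-\pi_n\|$.

In all cases below, the Gibbs measure $\pi$ on $\mathbb Z^d$ is unique and the infinite-volume spectral gap
$$\lambda=\inf_{g\text{ local}}\mathcal E(g)/\operatorname{Var}_\pi g$$
is positive. The Ising model has $S=\{\pm1\}$ and $\pi_n\propto\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x)$. We write $\bar\sigma_x$ for $\sigma_x$ minus its equilibrium mean.

### Previous results

At $\beta=0$ the profile was found by Diaconis, Graham and Morrison [DGM]. Lubetzky and Sly proved cutoff for the Ising model under strong spatial mixing, with window $O(\log\log n)$ [LS1]. They later obtained an $O(1)$ window for all $\beta<\beta_c$, and for large $\beta$ with $h\ne0$ [LS3]. That window is centred at an implicit time defined through the magnetization.

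Holley [Ho] identified $\lambda$ as the exponential decay rate of the magnetization. Minlos [Mi] described the bottom of the spectrum for small $\beta$.

For non-monotone systems such as the Potts model, cutoff at sufficiently high temperature was proved in [LS2]. For the Potts model at small $\beta$, Sly and Yang [SY] recently obtained an $O(1)$ window and located it. Pedrotti and Salez bound the window by a local Poincaré constant, which gives a bounded window under positive curvature (see the account in [SY, §1]).

Profiles for Glauber dynamics have been obtained for the Curie–Weiss model [KP] and the lattice free field [GG]. To my knowledge, none was known for the lattice Ising model at any fixed $\beta>0$.

### New results

**Theorem 1.** *Consider the Ising model with $d\ge1$ and $\beta>0$, where $\beta<\beta_c(d)$ or $h\neq0$. The infinite-volume limits*
$$A_\pm=\lim_{t\to\infty}\pm e^{\lambda t}P_t\bar\sigma_0(\pm),\qquad Z=\lim_{t\to\infty}e^{\lambda t}\sum_x\operatorname{Cov}_\pi(\sigma_x,P_t\sigma_0)$$
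*exist in $(0,\infty)$. For fixed $s\in\mathbb R$ and $t=\frac d{2\lambda}\log n+s$,*
$$\|\mu^\pm_{n,t}-\pi_n\|\to\operatorname{erf}\Big(\frac{A_\pm e^{-\lambda s}}{\sqrt{8Z}}\Big),\qquad d_n(t)\to\operatorname{erf}\Big(\frac{\max(A_+,A_-)\,e^{-\lambda s}}{\sqrt{8Z}}\Big).$$

Thus a constant configuration is the worst start up to $o(1)$ in total variation. For $d=1$ and $h=0$, the constants are $\lambda=1-\tanh2\beta$, $A_\pm=1$ and $Z=e^{2\beta}$.

*Strong spatial mixing* (SSM) means the following. For every cube $Q$, every $\Lambda\subset Q$, and boundary conditions differing at one site $y\notin Q$, the two conditional laws of $\sigma_\Lambda$ are within $C|\Lambda|e^{-c\,d(y,\Lambda)}$ in total variation.

**Theorem 2.** *For any system as above with SSM, there are times $t_n\sim\frac d{2\lambda}\log n$ such that*
$$d_n(t_n+s)\to\operatorname{erf}(e^{-\lambda s}/\sqrt8)\qquad(s\in\mathbb R).$$

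By [MOS, DRT], this covers the planar $q$-state Potts model for every $q$ and every $\beta<\beta_c(q)$. In this generality we locate $t_n$ only up to $o(\log n)$.

In the monotone coupling of the Ising dynamics, an update at $x$ carries a uniform mark $U$. It sets $\sigma_x=+$ exactly when
$$U\le\tfrac12\Big(1+\tanh\Big(\beta\sum_{y\sim x}\sigma_y+h\Big)\Big).$$
Let $\mathsf T_n$ be the time at which the all-plus and all-minus chains on $\mathbb T_n$ meet.

**Theorem 3.** *Under the hypotheses of Theorem 1, there is $\rho\in(0,\infty)$ such that*
$$\mathbb P(\lambda\mathsf T_n-d\log n\le s)\to\exp(-\rho e^{-s}),$$
*and all moments converge. The spectral gap $\lambda_n$ on $\mathbb T_n$ tends to $\lambda$, so $\lambda_n^2\operatorname{Var}\mathsf T_n\to\pi^2/6$.*

This proves the conjecture of [CEGW] for the Ising heat-bath process above the critical temperature.

### Method

We adapt the scheme that Deshayes and Rolla [DR], building on [AEGR], used for the subcritical contact process. *Good points* make mesoscopic boxes independent. A surviving history passes through *break points*, where it reduces to one site and renews. This yields exact exponential asymptotics.

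Here the history is the update support of [LS1]. Its renewal structure at small $\beta$ is also used in [SY]. The minimal-path argument of [DR] relies on the description of the contact process by open paths. We replace it by a drift estimate that holds throughout the regime of Theorem 1 (Section 5).

To control total variation we must also discard the corridors between boxes, which is done by an entropy inequality (Section 3). The comparison with a torus of polylogarithmic size follows [LS1].

## 2. Locality

Constants $c,C$ depend only on the model and on parameters already fixed. Write $B(x,u)$ for a ball and $\Lambda^{+u}$ for the $u$-neighbourhood of $\Lambda$.

Fix $L\ge1$ and let $Q_x=x+\{0,\dots,L-1\}^d$. Suppose these blocks are updated by independent Poisson clocks of rate at most one. Influence travels along time-ordered sequences of updated blocks in which consecutive blocks are within distance $r$. The expected number of such sequences of length $j$ in time $t$, with a prescribed end, is at most $(Ct)^j/j!$. This gives the good-point estimate, for some constant $\kappa$:

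**(F)** If $u\ge\kappa(t+1)$, then influence to or from a given site travels distance $u$ in time $t$ with probability at most $e^{-u}$.

For $U\subset\mathbb T_M$, put rate-one clocks on the blocks $Q_x$ with $x\in U$. Let $K_{U,u}$ be the random product of the kernels $\Pi_{Q_x}$, taken in the order of the rings during $[0,u]$. Sections 2–4 use only the following healing property.

**(H)** There are $L,c,C$ with the following property. For large $M$, $1\le u\le\sqrt M$, configurations $\sigma,\sigma'$ differing only at $y$, and $U\supset B(y,Cu)$,
$$\mathbb E\|K_{U,u}(\sigma,\cdot)-K_{U,u}(\sigma',\cdot)\|\le Ce^{-cu}.$$

For the Ising model, let $\Psi_t$ be the random map sending the initial state to the state at time $t$ in the monotone coupling. Put
$$D_t=\{x:\Psi_t(+)_x\ne\Psi_t(-)_x\},\qquad q(t)=\mathbb P(0\in D_t)\quad\text{on }\mathbb Z^d.$$
Exponential weak mixing holds for $\beta<\beta_c$ [DRT] and for $h\ne0$ [O]. By [MO, Theorem 3.1], it implies
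$$q(t)\le Ce^{-ct}.\tag{1}$$

**Lemma 1.** *Property (H) holds under the hypotheses of Theorem 1 or of Theorem 2.*

*Proof.* For the Ising model take $L=1$ and use common marks. By (F), outside an event of probability $Ce^{-cu}$, two things hold. The disagreements stay in $B(y,\kappa(u+1))$, and on this ball each copy equals an infinite-volume dynamics driven by the same marks. These infinite-volume dynamics agree on the ball at time $u$, except with probability $Cu^dq(u)$.

Under SSM we use path coupling, as in [DSVW]. A single disagreement is removed by each of the $L^d$ blocks containing it. It affects $O(L^{d-1})$ other blocks. By SSM, each of those can be coupled so as to create $O(\log^dL)$ disagreements in expectation.

Take $L$ large and couple every update optimally for the Hamming distance. By the triangle inequality, that distance contracts at rate at least one while the disagreements remain in $B(y,Cu/2)$. Blocks farther than $r$ from all disagreements are resampled identically. So by (F), the disagreements leave this ball with probability at most $e^{-u}$. ∎

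A block has finitely many relevant boundary conditions, so
$$\|g-\Pi_{Q_x}g\|_2^2\le C\sum_{y\in Q_x}\mathcal E_y(g).\tag{2}$$

**Conventions.** Let $\ell$ be a large integer, put $w=\ell^3$, and consider tori $\mathbb T_M$ with $\ell^4\le M\le e^\ell$. A quantity is *negligible* if it is $O(e^{-a\ell})$ for every fixed $a$, uniformly in all other choices. We write $\approx$ and $\preceq$ for equality and inequality up to a negligible additive error. For measures, $\approx$ refers to total variation. We always apply (H) with $u=\ell^2$ in this setting.

Write $H(\cdot|\cdot)$ for relative entropy. Suppose $|\Lambda|\le e^{d\ell}$, and let $\nu,\nu'$ be laws on $S^\Lambda$ whose atoms are all at least $e^{-C|\Lambda|}$. Marginals of $\pi_M$ have this property. We use two continuity facts.

- **(C1)** If $\mu\approx\mu'$, then $H(\mu|\nu)\approx H(\mu'|\nu)$. Indeed, by Fano's inequality the difference is at most $C|\Lambda|\,\|\mu-\mu'\|^{1/2}$.
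- **(C2)** If $\nu\approx\nu'$ and $\mu\le2\nu$, then $H(\mu|\nu)\approx H(\mu|\nu')$. Indeed, $\nu|\log(\nu/\nu')|\le C|\Lambda|\,|\nu-\nu'|$ pointwise.

**Lemma 2.** *(a) Under $\pi_M$, any two conditionings outside $\Lambda^{+w}$ give negligibly close laws for $\sigma_\Lambda$.*

*(b) If $\Lambda_1,\dots,\Lambda_N$ are at mutual distances greater than $3w$, then*
$$\pi_M|_{\bigcup\Lambda_i}\ge(1-\varepsilon)\bigotimes_i\pi_M|_{\Lambda_i}$$
*with $\varepsilon$ negligible.*

*Proof.* (a) Both conditional measures are invariant under $K_{U,\ell^2}$ for $U=\Lambda^{+3w/4}$. Given two initial states, make them agree on $\Lambda^{+w/2}$ one site at a time. By (H), this changes the output law negligibly. By (F), the remaining differences reach $\Lambda$ with negligible probability.

(b) By iteration it suffices to treat two sets, with configurations $\xi,\xi'$. Let $\zeta$ be the configuration on the separating shell $\Lambda_1^{+(w+r)}\setminus\Lambda_1^{+w}$. The Markov property and Cauchy–Schwarz give
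$$\frac{\pi_M(\xi,\xi')}{\pi_M(\xi)\pi_M(\xi')}=\sum_\zeta\frac{\pi_M(\zeta|\xi)\pi_M(\zeta|\xi')}{\pi_M(\zeta)}\ge\Big(\sum_\zeta\sqrt{\pi_M(\zeta|\xi)\pi_M(\zeta|\xi')}\Big)^2.$$
The right side is $\approx1$, by (a) applied to the shell. ∎

Part (a) shows that $\pi$ is unique. It also shows that $\pi_M|_B\approx\pi|_B$ for every cube $B$ such that $B^{+2w}$ fits in $\mathbb T_M$. Using local test functions, we get $\limsup\lambda_M\le\lambda$.

By (H) and (F), the block dynamics on $\mathbb Z^d$ makes the oscillation of each local function decay at a fixed exponential rate. So it has a spectral gap, and (2) gives $\lambda>0$.

## 3. An entropy inequality for corridors

For a law $\mu$ on $S^{\mathbb T_M}$, define the conditional entropy
$$H_\Lambda(\mu)=H(\mu|\mu\Pi_\Lambda)=H(\mu|\pi_M)-H(\mu\Pi_\Lambda|\pi_M).$$
The last term equals the relative entropy of the marginals on $\Lambda^c$. In particular, $H_\Lambda$ increases with $\Lambda$.

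If $Q\subset\Lambda$ or $d(Q,\Lambda)>r$, then $\Pi_Q$ and $\Pi_\Lambda$ commute. In these two cases, data processing gives
$$H_\Lambda(\mu\Pi_Q)\le H_\Lambda(\mu).\tag{3}$$

**Lemma 3.** *For large $\ell$, every $\Lambda\subset\mathbb T_M$, and every law $\mu=g^2\pi_M$ with $g\ge0$,*
$$H_\Lambda(\mu)\preceq\ell^{6d+5}\sum_{x\in\Lambda^{+4w}}\mathcal E_x(g).$$

*Proof. Step 1: reduction to balls.* Let $K=K_{\Lambda^{+w},\ell^2}$, and let $Q_1,Q_2,\dots$ be its successive blocks. The laws $\mu$ and $\mu\Pi_\Lambda$ can be coupled to agree off $\Lambda$. Hence (H) gives $\mathbb E\|\mu K-\mu\Pi_\Lambda K\|\approx0$. By (C1) and data processing, $\mathbb EH(\mu K|\pi_M)\preceq H(\mu\Pi_\Lambda|\pi_M)$. Therefore
$$H_\Lambda(\mu)\preceq\mathbb E\big[H(\mu|\pi_M)-H(\mu K|\pi_M)\big]=\mathbb E\sum_jH_{Q_j}(\mu\Pi_{Q_1}\cdots\Pi_{Q_{j-1}}).$$

To bound the $j$th term, start with the set $\Gamma_j=Q_j$. For $i=j-1,\dots,1$, add $Q_i$ to $\Gamma_j$ if it is within distance $r$ of the current set. At each stage, monotonicity and (3) allow us to remove $\Pi_{Q_i}$. So the $j$th term is at most $H_{\Gamma_j}(\mu)$.

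By (F), outside a negligible event, $\Gamma_j\subset B(x,w)$ whenever $Q_j$ is the block at $x$. The whole sum is always at most $H(\mu|\pi_M)\le CM^d$. Thus
$$H_\Lambda(\mu)\preceq\ell^2\sum_{x\in\Lambda^{+w}}H_{B(x,w)}(\mu).\tag{4}$$

*Step 2: one ball.* Let $B=B(x,w)$. Every law $\nu$ on a finite set satisfies
$$\operatorname{Ent}_\nu g^2\le(2+\log(1/\min\nu))\operatorname{Var}_\nu g$$
by [DS, Appendix]. Applying this to the conditional laws on $B$ gives $H_B(\mu)\le Cw^d\|g-\Pi_Bg\|_2^2$.

Put
$$\bar K=\mathbb EK_{B^{+w},\ell^2}=\exp\Big(\ell^2\sum_{y\in B^{+w}}(\Pi_{Q_y}-I)\Big).$$
By (H), the operator $(I-\Pi_B)\bar K$ has negligible norm on $L^\infty$. Its norm on $L^1$ is at most $2$. By interpolation, its norm on $L^2$ is negligible. The spectral theorem and $(1-e^{-a})^2\le a$ now give
$$\|g-\Pi_Bg\|_2^2\preceq\|g-\bar Kg\|_2^2\le\ell^2\sum_{y\in B^{+w}}\|g-\Pi_{Q_y}g\|_2^2.$$
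Insert (2) and sum in (4). Each $\mathcal E_x$ receives a coefficient at most $C\ell^4w^{2d}\le\ell^{6d+5}$. ∎

**Lemma 4.** *For large $M$, all $\sigma$, and all $t\ge(\log M)^C$,*
$$\|d\mu^\sigma_{M,t}/d\pi_M-1\|_\infty\le1/M.$$

*Proof.* Apply Lemma 3 to $|g|/\|g\|_2$, with $\Lambda=\mathbb T_M$ and $\ell=\lceil\log M\rceil$. For every real $g$ this gives
$$\operatorname{Ent}g^2\le\ell^{6d+5}\mathcal E(g)+\tfrac14\|g\|_2^2.$$
If $\pi_M(g\ne0)\le\frac12$, then $\operatorname{Ent}g^2\ge(\log2)\|g\|_2^2$. Apply these two inequalities to the positive and negative parts of $g$ minus a median. This yields $\operatorname{Var}g\le3\ell^{6d+5}\mathcal E(g)$.

Rothaus's inequality $\operatorname{Ent}g^2\le\operatorname{Ent}(g-\pi_Mg)^2+2\operatorname{Var}g$ then gives a log-Sobolev inequality with constant $C\ell^{6d+5}$. By [DS, §3], a reversible chain satisfying $\operatorname{Ent}g^2\le\alpha\,\mathcal E(g)$ is within $e^{-a}$ of equilibrium in relative sup norm after time $C\alpha(1+a+\log\log(1/\min\pi_M))$. Take $a=\log M$. ∎

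## 4. The Gaussian profile

Set
$$\ell=\lceil\log n\rceil,\qquad R=\ell^{6d+12},\qquad m=R^2,\qquad\delta=1/\ell.$$
Let $t_1=(\log m)^C=o(\ell)$ be the time given by Lemma 4 for $\mathbb T_m$. In this section, $t$ ranges over $[a\ell,\ell/a]$ for an arbitrary fixed $a\in(0,1)$.

Fix a nonempty set $S_0\subset S$. All maxima over $\sigma$ are over configurations with values in $S_0$. Define
$$V(t)=\max_\sigma\|d\mu^\sigma_{m,t}/d\pi_m-1\|_2^2,\qquad v(t)=(n/m)^dV(t).$$

**Proposition 5.** *Suppose $t=t(n)$ satisfies $v(t+s)\to v_0\in(0,\infty)$, uniformly for $|s|\le2\delta$. Then*
$$\max_\sigma\|\mu^\sigma_{n,t}-\pi_n\|\to\operatorname{erf}\big(\sqrt{v_0/8}\big).$$

*Proof. Step 1: independent boxes.* Let $B$ be a cube of side $R$, put $\nu=\pi_m|_B$, and define
$$G(t)=\max_\sigma H(\mu^\sigma_{m,t}|_B\,|\,\nu),\qquad\mathsf H_M^\sigma(t)=H(\mu^\sigma_{M,t}|\pi_M).$$
For $M\in\{m,n\}$, place $N_M=\lfloor M/(R+4w)\rfloor^d$ translates of $B$ in $\mathbb T_M$, at mutual distances greater than $3w$. Let $\Delta$ be any translate of their union.

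By (F) and Lemma 2,
$$\mu^\sigma_{M,t}|_\Delta\approx\bigotimes_i\mu_i,\qquad\pi_M|_\Delta\approx\nu^{\otimes N_M}.\tag{5}$$
Here $\mu_i$ is the marginal on $B$ of the dynamics on $\mathbb T_m$, started from a state that copies $\sigma$ on the $(w+r)$-neighbourhood of the $i$th cube. These neighbourhoods are disjoint. So a single $\sigma$ can make every $\mu_i$ attain $G(t)$.

By Lemma 4, $\mu_i\le2\nu$ and $\mu^\sigma_{m,t}\le2\pi_m$. Thus (5), Lemma 2, (C1) and (C2) give
$$H(\mu^\sigma_{M,t}|_\Delta\,|\,\pi_M|_\Delta)\preceq N_MG(t),\qquad N_mG(t)\preceq\max_\sigma\mathsf H_m^\sigma(t).\tag{6}$$
The first bound uses the pointwise inequality in Lemma 2(b). The second uses the optimal $\sigma$ and restriction to $\Delta$.

*Step 2: discarding the corridors.* Choose the translate $\Delta$ uniformly at random. A given site is within distance $4w$ of $\Delta^c$ with probability at most $Cw/R$. Write $f=d\mu^\sigma_{M,t}/d\pi_M$. Lemma 3 and the inequality $\mathcal E(\sqrt f)\le\mathcal E(f,\log f)$ give
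$$\mathbb E_\Delta H_{\Delta^c}(\mu^\sigma_{M,t})\preceq\ell^{-3}\mathcal E(\sqrt f)\le-\ell^{-3}\frac d{dt}\mathsf H^\sigma_M(t).\tag{7}$$
Together with (6), this yields
$$\mathsf H^\sigma_M(t)\preceq N_MG(t)-\ell^{-3}\frac d{dt}\mathsf H^\sigma_M(t).$$
Integrate this differential inequality over $[t-\delta,t]$. The initial value contributes at most $CM^de^{-\ell^2}$, which is negligible. Hence
$$\mathsf H^\sigma_M(t)\preceq N_M\max_{[t-\delta,t]}G.\tag{8}$$

By Lemma 4, $\max_\sigma\mathsf H^\sigma_m=(\frac12+o(1))V$. Also $N_n/N_m\sim(n/m)^d$. So (6) and (8), with $M=m$, imply
$$N_n\max_{[t-2\delta,t+\delta]}G\le\frac{v_0}2+o(1),\qquad N_n\max_{[t,t+\delta]}G\to\frac{v_0}2.\tag{9}$$

*Step 3: product measures.* Write $\mu_i=(1+\xi_i)\nu$. Then $|\xi_i|\le1/m$ and $H(\mu_i|\nu)=(\frac12+o(1))\|\xi_i\|_2^2$.

Suppose $\sum_iH(\mu_i|\nu)\to v'/2<\infty$. By Lindeberg's theorem, $\sum_i\log(1+\xi_i)$ converges under $\nu^{\otimes N_n}$ to a Gaussian $X$ with mean $-v'/2$ and variance $v'$. Therefore
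$$\Big\|\bigotimes_i\mu_i-\nu^{\otimes N_n}\Big\|\to\mathbb E(1-e^X)_+=\operatorname{erf}\big(\sqrt{v'/8}\big).\tag{10}$$

*Step 4: conclusion.* Distance to equilibrium is nonincreasing in time. For the lower bound, choose a time in $[t,t+\delta]$ that maximizes $G$, and the optimal $\sigma$ for that time. Restrict to $\Delta$ and use (5), (9) and (10).

For the upper bound, fix any $\sigma$. By (8) and (9), $\mathsf H^\sigma_n(t-\delta)=O(1)$. Integrating (7), we find $u\in[t-\delta,t]$ and $\Delta$ such that $\mu=\mu^\sigma_{n,u}$ satisfies $H_{\Delta^c}(\mu)=O(\ell^{-2})$. Pinsker's inequality gives
$$\|\mu-\pi_n\|\le\|\mu\Pi_{\Delta^c}-\pi_n\|+o(1)=\big\|\mu|_\Delta-\pi_n|_\Delta\big\|+o(1).$$
Now use (5), (9) and (10), passing to subsequences along which $\sum_iH(\mu_i|\nu)$ converges. ∎

**Lemma 6.** *If $S_0=S$, then $G(t)\le e^{-2\lambda t+o(\ell)}$ and $V(t)=e^{-2\lambda t+o(\ell)}$.*

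*Proof.* Averaging over $\sigma\sim\pi_m$ in the spectral decomposition gives $V(t)\ge e^{-2\lambda_mt}$. We already know that $\limsup\lambda_m\le\lambda$.

For the upper bounds, let $\xi=d\mu^\sigma_{m,t}|_B/d\nu-1$, so that $|\xi|\le1$. Lemma 4 gives
$$\|\xi\|_2^2=P_t\xi(\sigma)\le2\|P_{t-t_1}\xi\|_{L^2(\pi_m)}\preceq2e^{-\lambda(t-t_1)}\|\xi\|_2.$$
In the last step we replaced the torus by $\mathbb Z^d$, using (F) and Lemma 2(a), and used $\pi(\xi)\approx0$.

Entropy is at most the $\chi^2$ divergence, so $G(t)\preceq4e^{-2\lambda(t-t_1)}$. The bound on $V$ follows from (8), since $N_m=e^{o(\ell)}$. ∎

**Proof of Theorem 2.** Take $S_0=S$. By reversibility, $V$ is a maximum of positive combinations of exponentials. So $\log v$ is convex. By Lemma 6, $\ell^{-1}\log v(a\ell)\to d-2\lambda a$ for every $a>0$. Convexity then forces the one-sided derivatives of $\log v$ at $a\ell$ to converge to $-2\lambda$, locally uniformly in $a$.

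Define $t_n$ by $v(t_n)=1$. Then $t_n\sim\frac d{2\lambda}\log n$, and $v(t_n+s)\to e^{-2\lambda s}$ locally uniformly in $s$. Apply Proposition 5. ∎

## 5. Break points

From now on we assume the hypotheses of Theorem 1. Write $\operatorname{supp}f$ for the set of sites on which $f$ depends. We first record Holley's identification of the rate:
$$q(t)\le e^{-\lambda t+o(t)},\qquad q(t)\ne O(e^{-\lambda't})\quad\text{for every }\lambda'>\lambda.\tag{11}$$
The first statement follows from Lemma 6 with $\ell=\lceil t\rceil$, Pinsker's inequality and (F). The second follows from the spectral theorem and the bound
$$\|P_tf-\pi f\|_\infty\le2\|f\|_\infty|\operatorname{supp}f|\,q(t).$$

Fix a large $T$, and let $\Psi^{(1)},\Psi^{(2)},\dots$ be independent copies of $\Psi_T$. For a local function $f$, define the dual chain
$$f_j=f\circ\Psi^{(1)}\circ\dots\circ\Psi^{(j)},\qquad\text{so that}\quad\mathbb Ef_j=P_{jT}f.$$
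A *break point* is a time $j$ at which $|\operatorname{supp}f_j|=1$. Put
$$\tau=\min\{j\ge1:|\operatorname{supp}f_j|\le1\}.$$
Let $\mathcal B$ be the event that $\tau$ is finite and is a break point. On $\mathcal B$, let $Y$ be the surviving site.

The *shape* of $f$ is its partition into level sets, modulo translations. The shapes of the $f_j$ form a Markov chain. All functions of exactly one spin have the same shape, which we call $o$. Define
$$W(f)=\sum_{x,y\in\operatorname{supp}f}(1+|x-y|),\qquad z_0=e^{\lambda T},\qquad\vartheta=e^{-3\lambda T/2}.$$
Only finitely many shapes have $W$ below a given bound.

**Lemma 7.** *For every sufficiently large $T$, there are $C$ and $W_0\ge1$ such that the following holds on $\mathbb Z^d$ and on all large tori. We have $\mathbb EW(f_1)\le CW(f)$ for all $f$, and $\mathbb EW(f_1)\le\vartheta W(f)$ whenever $W(f)>W_0$.*

*Proof.* Let $F_x=\operatorname{supp}(\sigma_x\circ\Psi_T)$. By monotonicity, $F_x$ is nonempty exactly when $x\in D_T$. Let $r_x$ be the largest distance from which influence reaches $x$ in time $T$, and put $J_x=(1+r_x)|F_x|$. Since $\operatorname{supp}f_1\subset\bigcup_{x\in\operatorname{supp}f}F_x$,
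$$W(f_1)\le\sum_{x,y\in\operatorname{supp}f}(1+|x-y|)J_xJ_y.$$
By (F) and (11),
$$\mathbb EJ_x\le CT^{d+1}q(T)+Ce^{-2\lambda T}\le e^{-\lambda T+o(T)}.$$
Fix $T$ so large that $(\mathbb EJ_x)^2<\vartheta/4$.

By (F), $J_x$ is approximated in $L^2$ by functions of the updates near $x$, uniformly over large tori. So $\mathbb EJ_xJ_y\le\vartheta/2$ once $|x-y|$ exceeds a constant. The remaining pairs contribute at most $C|\operatorname{supp}f|\le C\sqrt{W(f)}$. ∎

Let $u_j=\mathbb P_o(f_j\text{ has shape }o)$ on $\mathbb Z^d$.

**Proposition 8.** *There are $z_1>z_0$ and $C$ such that, on $\mathbb Z^d$ and on all large tori,*
$$\mathbb E_f[W(f_j);\tau>j]\le Cz_1^{-j}W(f)\qquad\text{for all }f,j.\tag{12}$$
*On $\mathbb Z^d$ we have $\mathbb E_o[z_0^\tau;\mathcal B]=1$ and $z_0^ju_j\to1/\bar\tau$, where $\bar\tau=\mathbb E_o[\tau z_0^\tau;\mathcal B]<\infty$.*

Thus avoiding break points is exponentially more costly than surviving.

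*Proof.* We first work on $\mathbb Z^d$. Let $\mathcal K$ be the finite set of shapes with $W\le W_0$ and at least two sites. Let $\zeta=\min\{j\ge1:W(f_j)\le W_0\}$, so that $\zeta\le\tau$. Lemma 7 gives
$$\mathbb E_f[W(f_j);\zeta\ge j]\le C\vartheta^jW(f).\tag{13}$$
For $f,g\in\mathcal K$ and $0<z<1/\vartheta$, the quantities
$$\mathsf M_z(f,g)=\mathbb E_f[z^\zeta;f_\zeta\text{ has shape }g],\qquad e_z(f)=\mathbb E_f[z^\zeta;f_\zeta\text{ has shape }o]$$
are therefore finite and continuous in $z$.

Moreover, $e_z(f)>0$. To see this, choose $x\in\operatorname{supp}f$ and values of the other support spins at which $f$ depends on $\sigma_x$. With positive probability, $x$ is not updated, while each other support site is updated exactly once, with a mark that forces the chosen value.

*Step 1: a criterion.* Put $\mathfrak h(f)=\mathbb E_f[z_0^\tau;\mathcal B]$. On $\mathcal K$ we have $\mathfrak h=\sum_{i\ge0}\mathsf M_{z_0}^ie_{z_0}$.

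Suppose $\mathfrak h$ is finite on a class $\mathcal C$ of shapes that is closed under transitions. Since $e_{z_0}>0$, the restriction of $\mathsf M_{z_0}$ to $\mathcal K\cap\mathcal C$ has spectral radius less than one. By continuity, the same holds for $\mathsf M_{z_1}$ for some $z_1\in(z_0,1/\vartheta)$. Split the path at its successive visits to $\mathcal K$, and use (13) for the first and last pieces. For $f\in\mathcal C$ this gives
$$\sum_jz_1^j\,\mathbb E_f[W(f_j);\tau>j]\le CW(f)\Big(1+\sum_i\big\|(\mathsf M_{z_1}|_{\mathcal K\cap\mathcal C})^i\big\|\Big).$$
So (12) holds on $\mathcal C$.

*Step 2: shapes accessible from $o$.* We have $u_j\le q(jT)$. By (11), the series
$$\sum_ju_jz^j=\sum_i\mathbb E_o[z^\tau;\mathcal B]^i$$
converges for $z<z_0$. Hence $\mathfrak h(o)\le1$.

Any accessible shape can be reached without returning to $o$, so $\mathfrak h$ is finite on all accessible shapes. By Step 1, (12) holds for them.

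Splitting at the last break point gives
$$q(jT)=\sum_{i\le j}u_{j-i}\,\mathbb P_o(\tau>i).$$
If $\mathfrak h(o)<1$, the generating function of the right side would converge beyond $z_0$. Since $q$ is nonincreasing, this would contradict (11). So $\mathfrak h(o)=1$. As $u_1>0$, the renewal theorem gives $z_0^ju_j\to1/\bar\tau$. It follows that $q(jT)\le Cz_0^{-j}$.

*Step 3: all shapes.* For any $f$,
$$\sum_{i\le j}\mathbb P_f(\tau=i,\mathcal B)\,u_{j-i}\le|\operatorname{supp}f|\,q(jT).$$
Multiply by $z_0^j$ and apply Fatou's lemma. This gives $\mathfrak h(f)<\infty$, so Step 1 proves (12) on $\mathbb Z^d$.

*Step 4: tori.* For fixed $j$ and $f\in\mathcal K$, the left side of (12) on $\mathbb T_m$ converges to its value on $\mathbb Z^d$, by (F). Split at $\zeta$ and use (13), which also holds on large tori. For all $f$ and all $m\ge m(j)$ we obtain
$$\mathbb E_f[W(f_j);\tau>j]\le C'(j+1)z_1^{-j}W(f),$$
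with $C'$ independent of $j$. Fix $j$ such that $C'(j+1)z_1^{-j}<z_0^{-j}$, and iterate using the Markov property. This gives (12) with a smaller $z_1>z_0$. ∎

## 6. Proof of Theorem 1

### The constants

Start the dual chain from $f=\sigma_0$. Each $f_j$ is increasing and $\{\pm1\}$-valued, so at a break point it equals some $\sigma_y$. Put
$$u_j(y)=\mathbb P(f_j=\sigma_y),\qquad\phi_i=\mathbb E[f_i-\pi(f_i);\tau>i].$$
Each $\phi_i$ is increasing and has mean zero. Also $\phi_0=\bar\sigma_0$, and $\|\phi_i\|_\infty\le Cz_1^{-i}$ by (12). Splitting at the last break point gives
$$P_{jT}\bar\sigma_0=\sum_{i\le j}\sum_yu_{j-i}(y)\,\theta_y\phi_i.\tag{14}$$
The same identity holds on $\mathbb T_m$, with $\pi_m$ in place of $\pi$.

By Proposition 8, uniformly in $s\in[0,T]$,
$$e^{\lambda(jT+s)}P_{jT+s}\bar\sigma_0(+)\to\frac{e^{\lambda s}}{\bar\tau}\sum_iz_0^iP_s\phi_i(+).$$
So $e^{\lambda t}P_t\bar\sigma_0(+)$ differs by $o(1)$ from a continuous $T$-periodic function. This holds for every large $T$. The periodic function therefore has every large number as a period, and is constant. The constant $A_+$ is positive, because $\phi_i(+)\ge0$ and $\phi_0(+)>0$. The same argument gives $A_-$.

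Next let $|f|\le1$ and $j=d(x,\operatorname{supp}f)$. Run the stationary dynamics for time $cj$, with $c$ small. By (F) and (1), each spin is determined by the updates within distance $j/3$, except with probability $Ce^{-c'j}$. Hence, on $\mathbb Z^d$ and on tori,
$$|\operatorname{Cov}(\sigma_x,f)|\le C|\operatorname{supp}f|e^{-c'j},\qquad\sum_x|\operatorname{Cov}(\sigma_x,f)|\le CW(f).\tag{15}$$

Let $k$ be a momentum in $(2\pi/m)\mathbb Z^d$ modulo $2\pi$. We allow $m=\infty$, meaning $\mathbb Z^d$ with arbitrary $k$. Define
$$a_m(k,z)=\mathbb E[z^\tau e^{\mathrm ik\cdot Y};\mathcal B],\qquad b_m(k,z)=\sum_{i,x}z^ie^{\mathrm ik\cdot x}\operatorname{Cov}(\sigma_x,\phi_i).$$
By (12) and (15), these power series have $i$th coefficients $O(z_1^{-i})$, uniformly in $k$ and in large $m$.

If $m\to\infty$ and $k\to k_*$, each coefficient converges, by (F), (15) and the local convergence $\pi_m\to\pi$. So $a_m(k,\cdot)$ and $b_m(k,\cdot)$ converge to $a_\infty(k_*,\cdot)$ and $b_\infty(k_*,\cdot)$, locally uniformly in $|z|<z_1$.

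Put $\chi_{m,k}(t)=\sum_xe^{\mathrm ik\cdot x}\operatorname{Cov}(\sigma_x,P_t\sigma_0)$. For small $z$, (14) gives
$$\sum_jz^j\chi_{m,k}(jT)=\frac{b_m(k,z)}{1-a_m(k,z)}.\tag{16}$$
Equation (14) and Proposition 8 also give
$$z_0^j\chi_{\infty,0}(jT)\to Z:=b_\infty(0,z_0)/\bar\tau.$$
By the FKG inequality, every term of $b_\infty(0,z_0)$ is nonnegative. One term is $\operatorname{Var}\sigma_0$, so $Z>0$.

Finally, $e^{\lambda t}\chi_{\infty,0}(t)$ is the limit over growing cubes $\Lambda$ of $e^{\lambda t}\langle g,P_tg\rangle$, where $g=|\Lambda|^{-1/2}\sum_{x\in\Lambda}\bar\sigma_x$. It is therefore nonincreasing in $t$, and so converges to $Z$ along real times.

### The bottom of the spectrum

On $\mathbb T_m$ let $\hat\sigma_k=m^{-d/2}\sum_xe^{\mathrm ik\cdot x}\bar\sigma_x$. Let $\mathcal H_k$ be the space of mean-zero functions that transform under translations as $\hat\sigma_k$ does. These spaces are orthogonal and invariant under $\mathcal L$, and together they span the mean-zero functions. Inner products are linear in the first argument.

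**Lemma 9.** *For each $\eta>0$ there is $\varepsilon>0$ such that the following holds for large $m$ and every $k$. Counting multiplicity, $-\mathcal L$ has at most one eigenvalue in $[0,\lambda+\varepsilon]$ on $\mathcal H_k$. If it exists, this eigenvalue is at least $\lambda-\eta$, and its normalized eigenfunction $\psi$ satisfies*
$$\big||\langle\psi,\hat\sigma_k\rangle|^2-Z\big|\le\eta.$$

*Proof.* Let $0\ne\psi\in\mathcal H_k$ satisfy $P_T\psi=\psi/z$ with $1<z<z_1$. For every real $f$, the sequence $z^j\langle\psi,f_j\rangle$ is a martingale. By (12), optional stopping gives
$$\langle\psi,f\rangle=\mathbb E[z^\tau\langle\psi,f_\tau\rangle].$$
The function $f_\tau$ is constant or affine in one spin. Also $\langle\psi,\sigma_y\rangle=e^{\mathrm ik\cdot y}\langle\psi,\sigma_0\rangle$. So $\langle\psi,\sigma_0\rangle=0$ would force $\psi=0$. The eigenvalue is therefore simple within $\mathcal H_k$. Taking $f=\sigma_0$ gives $a_m(k,z)=1$.

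Consider any sequence of such eigenfunctions with $m\to\infty$, $k\to k_*$ and $z\to z_*\le z_0$. Then $a_\infty(k_*,z_*)=1$. Since $\mathbb E_o[z_0^\tau;\mathcal B]=1$, this forces $z_*=z_0$, and $e^{\mathrm ik_*\cdot Y}=1$ almost surely on $\mathcal B$.

Each neighbour $y$ of $0$ is a possible value of $Y$. Indeed, force the spins at the other neighbours, leave $y$ without updates, and then update $0$ with a mark that makes it copy $\sigma_y$. This has positive probability because $\beta>0$. Hence $k_*=0$.

The root $z_0$ of $a_\infty(0,\cdot)=1$ is simple. By Hurwitz's theorem, two distinct roots of $a_m(k,\cdot)=1$ cannot both converge to it.

Finally, $\chi_{m,k}(t)=\langle\hat\sigma_k,P_t\hat\sigma_k\rangle$. Comparing the residue of (16) at $z$ with the spectral decomposition gives
$$|\langle\psi,\hat\sigma_k\rangle|^2=\frac{b_m(k,z)}{z\,\partial_za_m(k,z)}\to\frac{b_\infty(0,z_0)}{\bar\tau}=Z.$$
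If the lemma failed for some $\eta$, then letting $\varepsilon\to0$ would produce a sequence contradicting one of these conclusions. ∎

Together with $\limsup\lambda_m\le\lambda$, the lemma shows that $\lambda_m\to\lambda$.

### Conclusion

Return to the scales of Section 4. Let $g=d\mu^\sigma_{m,t}/d\pi_m-1$, and define the linear map $\mathcal Ag=(\langle g,\hat\sigma_k\rangle)_k$. The $\hat\sigma_k$ are orthogonal and have bounded norms by (15), so $\mathcal A$ has bounded norm. By Parseval's identity,
$$\|\mathcal Ag\|_2^2=\sum_x(P_t\bar\sigma_x(\sigma))^2.$$

Write $g=g'+g''$, where $g'$ is the spectral projection onto eigenvalues at most $\lambda+\varepsilon$. Lemmas 4 and 9 give
$$\|g''\|_2\le e^{-(\lambda+\varepsilon)(t-t_1)}=o(e^{-\lambda t}),\qquad\big|\|\mathcal Ag'\|_2^2-Z\|g'\|_2^2\big|\le\eta\|g'\|_2^2.$$
Since $\eta$ is arbitrary, we obtain, uniformly in $\sigma$,
$$\|g\|_2=(1+o(1))\Big(\frac1Z\sum_x(P_t\bar\sigma_x(\sigma))^2\Big)^{1/2}+o(e^{-\lambda t}).$$

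By monotonicity, $P_t\bar\sigma_x(-)\le P_t\bar\sigma_x(\sigma)\le P_t\bar\sigma_x(+)$. By (F) and Lemma 2, the two extremes differ negligibly from their infinite-volume values. Hence
$$v(t)\sim\frac{A^2}Z\,n^de^{-2\lambda t}.$$
Here $A=A_\pm$ if $S_0$ is the single spin value $\pm$, and $A=\max(A_+,A_-)$ if $S_0=S$. Proposition 5 completes the proof. ∎

## 7. Proof of Theorem 3

Theorem 1 gives $q(t)\sim\frac12(A_++A_-)e^{-\lambda t}$. For a finite nonempty $\Lambda\subset\mathbb Z^d$, start the dual chain from $\sum_{x\in\Lambda}\sigma_x$. Then
$$\mathbb P(D_t\cap\Lambda\ne\emptyset)=\mathbb E[q(t-\tau T);\mathcal B,\tau T\le t]+O(\mathbb P(\tau T>t)).$$
By (12) and dominated convergence,
$$\lim_{t\to\infty}e^{\lambda t}\,\mathbb P(D_t\cap\Lambda\ne\emptyset)\quad\text{exists and is finite}.\tag{17}$$

We also need the two-point bound
$$\mathbb P(0,y\in D_t)\le Ce^{-\lambda t}e^{-\lambda u/2},\qquad u=\min(t,c|y|).\tag{18}$$
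To prove it, let $F_0,F_y$ be the supports of the two spins over the last $u$ units of time. The event requires that $F_y\ne\emptyset$ and that $F_0$ meets the independent set $D_{t-u}$. So its probability is at most $q(t-u)\,\mathbb E[|F_0|;F_y\ne\emptyset]$. For small $c$, (F) bounds this expectation by
$$C(1+u)^de^{-2\lambda u}+Ce^{-c'|y|}\le Ce^{-3\lambda u/2},$$
where $c'$ does not depend on $c$. This proves (18).

*The limit law.* On $\mathbb T_n$ take $t=(d\log n+s)/\lambda$. Let $\Lambda_j$ be the set of lexicographically negative points of $B(0,j)$. Let $I_x$ be the indicator that $x\in D_t$ and $D_t\cap(x+\Lambda_j)=\emptyset$.

Apply (17) to $\Lambda_j\cup\{0\}$ and to $\Lambda_j$, and use (F). This gives $n^d\mathbb EI_0\to\rho_je^{-s}$. The constants $\rho_j$ decrease to some $\rho\ge0$.

By (F), up to errors smaller than any power of $1/n$, we may replace each $I_x$ by a function of the updates within distance $t^2/3$ of $x$. The Chen–Stein bound [AGG, Theorem 1] then gives
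$$\Big|\mathbb P\Big(\sum_xI_x=0\Big)-e^{-n^d\mathbb EI_0}\Big|\le Cn^dt^{2d}(\mathbb EI_0)^2+n^d\sum_{0<|y|\le t^2}\mathbb EI_0I_y+o(1).$$
We have $I_0I_y=0$ for $0<|y|\le j$. So by (18), the right side is at most $C_se^{-cj}+o(1)$.

Suppose $D_t\ne\emptyset$ but every $I_x$ vanishes. Then we can walk indefinitely in $D_t$ with steps in $\Lambda_j$. The lift of this walk to $\mathbb Z^d$ never repeats a site. Hence $D_t$ contains two points at a distance in $(j,2j]$. By (18), this also has probability at most $C_se^{-cj}+o(1)$.

Letting $n\to\infty$ and then $j\to\infty$, we obtain $\mathbb P(\mathsf T_n\le t)\to\exp(-\rho e^{-s})$.

*Tails and moments.* Let $t_*=(2d/\lambda)\log n$. For $0\le t\le t_*$ we have
$$\mathbb E|D_t|\asymp n^de^{-\lambda t},\qquad\operatorname{Var}|D_t|\le Cn^de^{-\lambda t}.$$
For the variance, use (18) at distances up to $C(t+1)$, and (F) at larger distances. Chebyshev's and Markov's inequalities give
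$$\mathbb P(\mathsf T_n\le t)\le Cn^{-d}e^{\lambda t},\qquad\mathbb P(\mathsf T_n>t)\le Cn^de^{-\lambda t}.$$
The first bound shows that $\rho>0$.

The function $\mathbb P(\mathsf T_n>t)$ is submultiplicative. So for $t\ge t_*$ it is at most $(Cn^{-d})^{\lfloor t/t_*\rfloor}\le e^{-\lambda t/8}$. Thus $\lambda\mathsf T_n-d\log n$ has uniformly exponential tails, and all its moments converge. The convergence $\lambda_n\to\lambda$ was noted after Lemma 9. ∎

The conjecture in [CEGW] concerns the number $\mathsf N_n$ of updates before coupling. Given $\mathsf N_n$, the time $\mathsf T_n$ is a sum of $\mathsf N_n$ independent exponentials of rate $n^d$. Hence
$$\mathbb E(\mathsf T_n-n^{-d}\mathsf N_n)^2=n^{-d}\,\mathbb E\mathsf T_n\to0.$$
So the limit law and the asymptotics of the mean and variance transfer to $n^{-d}\mathsf N_n$.
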